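\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{ther}{Theorem}
\newtheorem{cor}[ther]{Corollary}

\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\cp{\mathbf{CP}^2}
\def\cpbar{\overline{\mathbf{CP}}{}^{2}}
\def\M{\mathcal{M}}
\def\NN{\mathcal{N}}
\def\PP{\mathcal{P}}
\def\EE{\mathcal{E}}
\def\ZZ{\mathcal{Z}}
\def\VV{\mathcal{V}}
\def\CC{\mathcal{C}}
\DeclareMathOperator{\diff}{Diff}
\DeclareMathOperator{\symp}{Symp}
\DeclareMathOperator{\emb}{Emb}
\DeclareMathOperator{\map}{Map}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SW}{SW}

\begin{document}

\title{Loops of diffeomorphisms of $S^2\times S^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The diffeomorphism group of a closed simply-connected manifold of even dimension other than $4$ has finitely generated homotopy groups~\cite{bkk}. In dimension $4$, gauge theory for families has produced counterexamples among manifolds with large second Betti number, and has left open what happens for the simplest manifolds. In this paper we settle the question for $S^2\times S^2$, by showing that the fundamental group of its diffeomorphism group has infinite rank. The same holds for all of its blow-ups, and there are parallel statements for symplectic forms and for metrics of positive scalar curvature on $S^2\times S^2$.

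Infinite generation of $\pi_1\diff$ was proved for the K3 surface by Baraglia~\cite{baraglia}, and for a broad class of manifolds including the elliptic surfaces by Lin~\cite{lin}. Their loops, like those of Smirnov~\cite{smirnov}, are attached to homology classes of square $-2$, and $S^2\times S^2$ has only one such class up to sign. Auckly and Ruberman~\cite{ar} obtained infinite generation in every degree, using stabilizations of large exotic manifolds; see~\cite{konno} for a survey. For $S^2\times S^2$ itself, a loop of infinite order goes back to Gromov~\cite{gromov}. There are also exotic families of diffeomorphisms of $S^4$, due to Watanabe~\cite{watanabe} and Kang--Park--Taniguchi~\cite{kpt}, but these give only finitely many independent classes in each degree.

A loop of diffeomorphisms of $M=S^2\times S^2$ determines an $M$-bundle over $S^2$. For each $k\ge1$ there is a spin$^c$ structure on $M$ whose first Chern class is $2k$ times the dual of a factor, and whose Seiberg--Witten moduli space has formal dimension $-2$. Counting solutions over all the fibers of the bundle gives an integer $\SW_k$. The difficulty is to find loops for which this count is not zero.

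Our loops are built in two stages, starting from $X=S^1\times Y$, where $Y$ is $0$-surgery on an amphichiral fibered knot. Surgery on a meridian of the knot can be done with two framings. For suitable knots both give the standard manifold
$$N=(S^1\times S^3)\,\#\,(S^2\times S^2),$$
and the symmetry of the knot induces a diffeomorphism of each copy of $N$ which reverses the generator of $\pi_1(N)$. The $1$-parameter invariants of these two diffeomorphisms add up, modulo $2$, to the ordinary Seiberg--Witten invariant of $X$, so one of them is odd. Composing with the obvious reflection of $N$ gives a homologically trivial diffeomorphism $f$ whose invariant is a non-zero integer. The invariant, and the device of composing reflections that come from different descriptions of one manifold, are due to Ruberman~\cite{rub1}.

In the second stage we do surgery on a circle generating $\pi_1(N)$, which turns $N$ into $M$. Dragging this circle around a factor of $S^2\times S^2$ gives a loop of circles, and we show that $f$ preserves this loop up to homotopy. The result is an $M$-bundle over a torus, whose invariant is a non-zero multiple of that of $f$. The bundle is trivial over one of the generators of the torus, so the base can be compressed to a sphere.

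\begin{ther}\label{main}
Let $M=(S^2\times S^2)\,\#\,j\cpbar$ with $j\ge0$. The $2$-parameter Seiberg--Witten invariants define a homomorphism
$$(\SW_k)_{k\geq1}:\pi_1\diff(M)\longrightarrow\bigoplus_{k\ge1}\Z$$
whose image has infinite rank. In particular, $\pi_1\diff(M)$ has a free abelian direct summand of infinite rank.
\end{ther}

The theorem applies to every rational surface other than $\cp$ and $\cp\#\cpbar$.

\begin{cor}\label{geom}
The fundamental group of each of the following spaces contains a free abelian group of infinite rank:
\begin{enumerate}
\item any component of the space of metrics of positive scalar curvature on $S^2\times S^2$;
\item the space of symplectic forms on $S^2\times S^2$ isotopic to a given product form.
\end{enumerate}
\end{cor}

\section{Definition of the invariants}\label{defsec}

All of our manifolds have $b^2_+=1$, so the invariants depend on a chamber. We fix one that can be followed through surgeries on circles, and then describe the effect of such a surgery.

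\subsection{Invariants of marked families}

Fix $j\geq 0$. A \emph{marked manifold} is a closed connected oriented $4$-manifold $Z$ with torsion-free homology, together with a basis $a,b,e_1,\dots,e_j$ of $H^2(Z;\Z)$ in which the only non-zero products are $a\cdot b=1$ and $e_i^2=-1$. For $k\geq1$ we use the spin$^c$ structure with first Chern class
$$c_k=2ka+e_1+\dots+e_j.$$
Its moduli space has formal dimension $\frac14(c_k^2-2\chi-3\sigma)=b_1(Z)-2$.

Given a metric $g$ and a self-dual $2$-form $\eta$, the equations are
$$F_A^+=q(\phi)+i\eta,\qquad D_A\phi=0,$$
where $A$ is a connection on the determinant line. Let $\omega_g$ be the self-dual harmonic form of norm $1$ with $a\cdot[\omega_g]>0$. We call $(g,\eta)$ \emph{admissible} if
\begin{equation}\label{chamber}
2\pi\,c_k\cdot[\omega_g]+\int_Z\eta\wedge\omega_g>0 .
\end{equation}
Reducible solutions occur only when the left side vanishes. The admissible pairs form a contractible space, preserved by diffeomorphisms that act trivially on $H^2$. If $j=0$, then $(g,0)$ is admissible for every $g$.

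A \emph{marked family} is a smooth bundle $\ZZ\to B$ of marked manifolds over a compact base, with locally constant marking. For a generic family of admissible pairs, the union $\M_k(\ZZ)$ of the moduli spaces of the fibers is a compact manifold of dimension $\dim B+b_1(Z)-2$; see~\cite{liliu}. Since we divide by all gauge transformations, the spin$^c$ structure need only be chosen locally over $B$. Orientations of $B$ and of the bundle of spaces $H^1(Z;\R)$ orient $\M_k(\ZZ)$.

When $B$ is closed and $\M_k(\ZZ)$ is $0$-dimensional, we write $\SW_k(\ZZ)$ for its number of points. This is an integer in the oriented case, and is otherwise taken modulo $2$. Admissible pairs extend over any cobordism of marked families, so $\SW_k(\ZZ)$ is independent of choices and is a cobordism invariant. There are three cases.
\begin{itemize}
\item If $b_1=2$ and $B$ is a point, we get the ordinary invariant $\SW_k(Z)$ in the chamber~\eqref{chamber}.
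\item If $b_1=1$ and $f$ is a diffeomorphism acting trivially on $H^2$, the mapping torus of $f$ gives Ruberman's invariant $\SW_k(f)$~\cite{rub1}. It lies in $\Z$ if $f$ acts trivially on $H^1$, and in $\Z_2$ in general.
\item If $b_1=0$, the bundle over $S^2$ with clutching function $\lambda\in\pi_1\diff(Z)$ gives an integer $\SW_k(\lambda)$.
\end{itemize}

\begin{lemma}\label{basic}
The invariants have the following properties.
\begin{enumerate}
\item $\SW_k(f)$ and $\SW_k(\lambda)$ are additive under composition.
\item For a given family, $\SW_k(\ZZ)=0$ for all but finitely many $k$.
\item If the fibers carry a family of metrics $g$ of positive scalar curvature with every $(g,0)$ admissible, then $\SW_k(\ZZ)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement is cobordism invariance, applied to a base which is a sphere with three holes. For the second, fix metrics on the fibers. By compactness of $B$, the numbers $c_k\cdot[\omega_g]$ tend to infinity with $k$, uniformly over $B$. So for large $k$ the pairs $(g,0)$ are admissible, and the usual bound for $\|F_A^+\|$ in terms of the scalar curvature shows that there are no solutions. For the third, the Weitzenb\"ock formula shows that every solution is reducible, and admissibility excludes reducibles.
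\end{proof}

\subsection{Surgery on a family of circles}

Let $\ZZ\to B$ be a marked family over a closed connected base. Suppose that it contains a subbundle with fiber $S^1\times D^3$ and structure group in $O(2)\times O(3)$, whose core circles are primitive in the first homology of the fibers. Let $\VV$ be the complementary bundle, with fiber $V$, and give $\partial V=S^1\times S^2$ the product metric. The gauge equivalence classes of flat spin$^c$ connections on $\partial V$ form a circle, containing one point for each of the two spin structures. These circles form a bundle $\PP\to B$.

By a \emph{surgery} of $\ZZ$ we mean a family $\ZZ'=\VV\cup\CC$, where $\CC$ is a bundle with fiber $D^2\times S^2$ that carries fiberwise metrics of positive scalar curvature, cylindrical near the boundary and inducing the given metric there. The spin structure of $D^2\times S^2$ determines a section $\sigma$ of $\PP$. Because the core circle is primitive, restriction gives isomorphisms $H^2(Z)\cong H^2(V)\cong H^2(Z')$. Thus $\ZZ'$ is marked, and $b_1(Z')=b_1(Z)-1$.

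The next lemma says that surgery cuts down the moduli space by a holonomy condition. Formulas of this kind are due to Ozsv\'ath and Szab\'o~\cite{os} for a single manifold, and to Qiu~\cite{qiu} for families; Qiu also applies them to moving circles.

\begin{lemma}\label{surgery}
There are a closed manifold $\NN$ and a map $h:\NN\to\PP$, transverse to the locus of spin structures, for which the following hold with suitable admissible parameters.
\begin{enumerate}
\item $\M_k(\ZZ)\cong\NN$, compatibly up to homotopy with the projections to $B$. If the $S^1\times D^3$ bundle is trivialized, so that $\PP=B\times U(1)$, then the holonomy of $A$ around the core is homotopic to the square of the $U(1)$ component of $h$.
\item For any surgery $\ZZ'$, we have $\M_k(\ZZ')\cong h^{-1}(\sigma)$.
\end{enumerate}
In the oriented case with trivialized $S^1\times D^3$ bundle, each identification respects orientations up to one overall sign.
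\end{lemma}

\begin{proof}
This is an instance of unobstructed gluing along a cylindrical neck~\cite[Chapter 4]{nicolaescu}, and we check the hypotheses. The spin$^c$ structure is torsion on $S^1\times S^2$. As the scalar curvature is positive, the only solutions of the $3$-dimensional equations are the flat connections, and their Dirac operators are invertible. They therefore form a Morse--Bott circle. Every finite energy solution on $\R\times S^1\times S^2$ is constant up to gauge.

Attach cylindrical ends to the fibers of $\VV$. Choose generic compactly supported perturbations satisfying~\eqref{chamber}, where now $\omega_g$ is the $L^2$ self-dual harmonic form. Let $\NN$ be the parameterized moduli space of finite energy solutions, and let $h$ be the limit at infinity. There are no reducibles, and no energy can escape along the end, so $\NN$ is compact. The usual unique continuation argument gives transversality, both with the limit free and with the limit fixed. Hence $\NN$ is smooth, and $h$ is transverse to the spin structures.

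Next let $C$ be $S^1\times D^3$ or $D^2\times S^2$, with a cylindrical end and positive scalar curvature. A finite energy solution on $C$ has $\phi=0$, and is flat because $C$ has no $L^2$ harmonic $2$-forms. The obstruction space vanishes, since $b^2_+(C)=0$ and the Dirac operator is invertible. For $S^1\times D^3$ the limit map identifies the moduli space with the whole circle of flat connections. For $D^2\times S^2$ the moduli space is the single point $\sigma$.

The stabilizer $U(1)$ of a solution on $C$ absorbs the gluing parameter, and $H^1(V;\Z)\to H^1(\partial V;\Z)$ is onto. So for a long neck the gluing theorem identifies the moduli space of the closed family with the fiber product, over $\PP$, of $\NN$ and the moduli space of the caps. Excision for determinant lines gives the assertion on orientations. As the neck lengthens, the forms $\omega_g$ converge to the $L^2$ harmonic forms on $V$, so the glued parameters are admissible. Finally, a glued solution is close on $S^1\times D^3$ to the flat connection specified by $h$. This gives the statement about holonomy, with a square because $A$ is a connection on the determinant line.
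\end{proof}

\section{Non-trivial loops of diffeomorphisms}

From now on $M=(S^2\times S^2)\,\#\,j\cpbar$ and $N=(S^1\times S^3)\,\#\,M$, with their standard markings. The first two subsections are devoted to the following calculation.

\begin{theorem}\label{oneparam}
For every positive $k\equiv3\pmod4$ there is a diffeomorphism $f$ of $N$, acting trivially on homology, for which the integer $\SW_k(f)$ is odd.
\end{theorem}

\subsection{Knots and the manifold $N$}

In this subsection $j=0$. Let $K\subset S^3$ be a knot with exterior $E$, and let $Y=E\cup(S^1\times D^2)$ be the result of an integer surgery on $K$. We choose coordinates on the solid torus so that the circles $S^1\times\{\text{pt}\}$ in its boundary are meridians of $K$. Write $S^1_t\times Y$ for the product with a circle. It contains the region
$$S^1\times Q,\qquad Q=S^1_t\times D^2 .$$
Remove from this region $S^1\times D^3$, where $D^3\subset Q$ is a small ball centered at $(1,0)$. For $\epsilon=0,1$, let $N_\epsilon(Y)$ be the result of gluing in $D^2\times S^2$ by the map
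\begin{equation}\label{gluck}
(\theta,v)\longmapsto(\theta,R_{\epsilon\theta}v)
\end{equation}
of $S^1\times S^2$, where $R_\theta$ is rotation through $\theta$ about a fixed axis.

For $n\ge1$, let $K_n$ be the connected sum of the $(2,4n+1)$ torus knot and its mirror image, and let $Y_n$ be $0$-surgery on $K_n$.

\begin{lemma}\label{standard}
Both $N_0(Y_n)$ and $N_1(Y_n)$ are diffeomorphic to $(S^1\times S^3)\,\#\,(S^2\times S^2)$.
\end{lemma}

The manifolds $N_1(Y)$ are versions of Scharlemann's manifold, and results of this type were proved by Akbulut~\cite{akbulut} and Tange~\cite{tange}. For the knots $K_n$ there is a short argument. It uses the following fact about torus surgery, which is in the spirit of~\cite{iwase,gompf}.

\begin{lemma}\label{even}
Let $W$ be obtained from $S^1\times T^2\times[0,1]$ by attaching a $2$-handle along $S^1\times\{x_0\}\times\{1\}$ with the product framing. Let $u:T^2\to S^1$ represent a primitive cohomology class, and put $\Psi(z,x)=(u(x)z,x)$. Then the diffeomorphism $\Psi^2$ of $S^1\times T^2\times\{0\}$ extends to a diffeomorphism of $W$ which is the identity on the other boundary component $\partial_+W$.
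\end{lemma}

\begin{proof}
We may assume that $u=1$ near $x_0$. Then $\Psi\times\mathrm{id}$ extends by the identity over the handle. Rotation of the first factor extends to a circle action on $\partial_+W$. Its orbit space is a punctured torus, whose boundary is the fixed circle. On $\partial_+W$ our diffeomorphism rotates each orbit by the corresponding value of $u$.

Homotope $u$ on the punctured torus, without fixing its boundary values, to a map which winds once across a neighborhood of a properly embedded arc and equals $1$ elsewhere. This changes the diffeomorphism of $\partial_+W$ by an isotopy. The preimage of the arc is a $2$-sphere, and the new diffeomorphism is the twist along that sphere by a loop in $\SO(3)$. Its square is isotopic to the identity, and we insert the isotopy in a collar of $\partial_+W$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{standard}]
Let $K$ and $Y$ be arbitrary for the moment. Let $c\subset E$ be the boundary of a disk in $S^3$ which meets $K$ transversally in two points, and let $Y'$ be obtained from $Y$ by $\pm1/2n$ surgery on $c$. We claim that $N_\epsilon(Y')\cong N_\epsilon(Y)$.

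Consider the torus $T=S^1_t\times c$ in $N_\epsilon(Y)$, with tubular neighborhood $\nu T$. The disk gives a pair of pants in $\{1\}\times E$, bounded by the longitude $c'\subset\partial\nu T$ of $c$ and by two circles $S^1\times\{p_\pm\}$ with $p_\pm\in\partial Q$. Join $p_\pm$ to the two poles $v_\pm\in\partial D^3$ of the rotation by disjoint arcs $\alpha_\pm$ in $Q-\operatorname{int}D^3$. The disks
$$(S^1\times\alpha_\pm)\cup(D^2\times\{v_\pm\})$$
cap off the pair of pants to an embedded disk $\Delta$ in the complement of $\nu T$, with boundary $c'$.

The vector field $\partial/\partial t$ is normal to the pair of pants, and extends to an $S^1$-invariant normal field along each $S^1\times\alpha_\pm$. By~\eqref{gluck}, the obstructions to extending it over the two disks $D^2\times\{v_\pm\}$ are $\epsilon$ and $-\epsilon$, since a rotation turns the tangent planes at its two poles in opposite senses. They cancel. Hence a neighborhood of $\partial\nu T\cup\Delta$ in the complement of $\nu T$ is the manifold $W$ of Lemma~\ref{even}, with $c'$ as the first circle factor.

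Now $N_\epsilon(Y')$ is obtained from $N_\epsilon(Y)$ by regluing $\nu T$ by $\Psi^{\pm2n}$, where $\Psi$ fixes $c'$ and $S^1_t$ and adds $c'$ to the meridian of $c$. By Lemma~\ref{even}, this map extends over the complement of $\nu T$. The claim follows.

Regard the unknot as the sum of the $(2,1)$ and $(2,-1)$ torus knots. Two surgeries of the kind just considered, of opposite signs, insert $2n$ and $-2n$ full twists and produce $K_n$. They change the framing by $8n$ and $-8n$. Thus $N_\epsilon(Y_n)\cong N_\epsilon(S^1\times S^2)$, and the latter is a surgery on $T^2\times S^2$ along one of the circle factors. The two framings of this circle are interchanged by a diffeomorphism which rotates $S^2$, so we may take $\epsilon=0$.

The resulting manifold bounds the spin $5$-manifold obtained by adding a $2$-handle to $T^2\times D^3$. The new handle cancels one of the two $1$-handles, after which the original $2$-handle is attached along a null-homotopic, hence trivial, circle. So the $5$-manifold is $(S^1\times D^4)\,\natural\,(S^2\times D^3)$, and its boundary is as stated.
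\end{proof}

\subsection{The $1$-parameter invariant}

Let $k=4n-1$ and $X=(S^1_t\times Y_n)\,\#\,j\cpbar$. Mark $X$ by letting $a$ be dual to the product of $S^1_t$ with a meridian, and $b$ dual to a capped-off Seifert surface. The Meng--Taubes formula~\cite{mt} says that in the chamber of small perturbations
$$\SW_k(S^1_t\times Y_n)=\pm\sum_{i\ge1}i\,d_{k+i},$$
where the $d_i$ are the coefficients of the symmetrized Alexander polynomial of $K_n$. The knot $K_n$ is fibered of genus $4n$, so the sum is $d_{4n}=\pm1$. By the blow-up formula~\cite{fs},
\begin{equation}\label{swx}
\SW_k(X)=\pm1 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{oneparam}]
As an oriented knot, $K_n$ is isotopic to its mirror image. Its exterior therefore has an orientation-reversing diffeomorphism which preserves the longitude and reverses the meridian. This extends to a diffeomorphism $\iota$ of $Y_n$, given on the surgery solid torus by $(\theta,w)\mapsto(-\theta,w)$. Put
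$$\rho(t,y)=(\bar t,\iota(y)).$$
Then $\rho$ preserves orientation, acts by $-1$ on $H^1$, and acts trivially on $H^2$. After an isotopy away from $S^1\times Q$ it is the identity on a ball, and so extends to $X$.

On $S^1\times D^3$ we have $\rho(\theta,v)=(-\theta,Lv)$ for a reflection $L$. Choose the axis in~\eqref{gluck} to lie in the plane of this reflection, so that $LR_\theta=R_{-\theta}L$. Then $\rho$ commutes with both gluing maps, and it extends over $D^2\times S^2$ by $(z,v)\mapsto(\bar z,Lv)$. We obtain diffeomorphisms $\rho_\epsilon$ of $N_\epsilon(Y_n)\,\#\,j\cpbar$, for $\epsilon=0,1$, which act by $-1$ on $H^1$ and trivially on $H^2$.

The mapping tori of $\rho_0$ and $\rho_1$ are both surgeries of the mapping torus of $\rho$, in the sense of section~\ref{defsec}. For $\epsilon=0$ the standard metric on the cap will do. For $\epsilon=1$ we add a collar which interpolates between the product metric on $S^1\times S^2$ and its pull-back by~\eqref{gluck}. In polar coordinates $(\vartheta,\psi)$ on $S^2$, the metrics
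$$d\theta^2+d\vartheta^2+\sin^2\!\vartheta\,(d\psi+s\,d\theta)^2,\qquad0\le s\le1,$$
are $\rho$-invariant and locally isometric to the product. Varying $s$ slowly along the collar gives positive scalar curvature.

Apply Lemma~\ref{surgery}. Since $\rho$ reverses the core circle, $\PP$ is a Klein bottle. The two surgeries determine different spin structures on $S^1\times S^2$, and hence disjoint sections $\sigma_0$ and $\sigma_1$. Each section is a one-sided curve, and $\sigma_0+\sigma_1$ is homologous modulo $2$ to a fiber of $\PP$. The intersection number of the closed $1$-manifold $h(\NN)$ with a fiber is the degree of $\NN\to S^1$, which is $\SW_k(X)$. So by~\eqref{swx},
$$\SW_k(\rho_0)+\SW_k(\rho_1)\equiv1\pmod2 .$$

Choose $\epsilon$ so that $\SW_k(\rho_\epsilon)$ is odd, and use Lemma~\ref{standard} to regard $\rho_\epsilon$ as a diffeomorphism of $N$. We may assume that the identification respects orientations and markings, by composing with a diffeomorphism that reflects or interchanges the factors of $S^2\times S^2$ before blowing up.

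The manifold $N$ has a second diffeomorphism $r$ with the same action on homology. To construct it, take the product of reflections on $S^1\times S^3$, rotation by $\pi$ of one factor on $S^2\times S^2$, and a linear involution on each $\cpbar$. Form the equivariant connected sum at points of the fixed surfaces. The Gromov--Lawson construction~\cite{gl} gives an $r$-invariant metric $g$ of positive scalar curvature, with necks as long as we please. As the necks lengthen, $e_i\cdot[\omega_g]$ tends to $0$ while $a\cdot[\omega_g]$ has a positive limit, so we can take $(g,0)$ admissible. By Lemma~\ref{basic}, $\SW_k(r)=0$. Hence $f=\rho_\epsilon\circ r$ acts trivially on homology and has odd invariant.
\end{proof}

\subsection{Loops of circles}

Let $\gamma\subset N$ be an embedded circle generating $\pi_1(N)=\langle t\rangle$. A loop of circles based at $\gamma$ has two homotopy invariants: the class in $\pi_1(N)$ traced by the base point of the circle, and the class in $H_2(N)$ of the torus that it sweeps out. In $S^1\times S^3$, Budney and Gabai~\cite{bg} found infinitely many loops of embeddings that these invariants do not see. We need to know that such loops disappear in the presence of an $S^2\times S^2$ summand. This is related to Kosanovi\'c's calculations of the Dax invariant~\cite{kosanovic}, but we give a direct proof.

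\begin{lemma}\label{circles}
The homomorphism $\pi_1(\emb(S^1,N),\gamma)\to\pi_1(N)\times H_2(N)$ is injective.
\end{lemma}

\begin{proof}
Evaluation at the base point gives an exact sequence
$$\pi_2(N)\xrightarrow{\,t-1\,}\pi_2(N)\longrightarrow\pi_1(\map(S^1,N),\gamma)\longrightarrow\pi_1(N).$$
Since $\pi_1(N)$ is infinite cyclic, the cokernel of $t-1$ is $H_2(N)$. So a loop in the kernel of our homomorphism bounds a disk of maps $S^1\to N$.

In a generic such disk, all but finitely many of the maps are embeddings. Each exception is an immersion with a single double point, with distinct tangent lines there. The double point divides the circle into two lobes, in classes $t^i$ and $t^{1-i}$. Homotopy implies isotopy for graphs in a $4$-manifold, so $i$ determines the immersion up to isotopy and reparameterization. Let $m_i$ be a small loop of embeddings that encircles it in the disk. This is well defined up to conjugacy and inversion, and it suffices to show that each $m_i$ is trivial.

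For $i=0$ the double point is a small kink, with local model
$$s\longmapsto(s^2,\ s^3-\delta s,\ xs,\ ys),\qquad\delta>0 .$$
The loop $m_0$ is a small circle about the origin in the $(x,y)$ plane. It contracts through embeddings if we first make $\delta$ negative and then shrink the circle.

For general $i$, let $S$ and $S'$ be the two factors of $S^2\times S^2$. They meet in one point and are disjoint from $\gamma$. Given an arc $w$ from $\gamma$ to a tubular neighborhood of $S$, define a loop of embeddings $\ell_S$ as follows. Push a finger of $\gamma$ along $w$. Move its tip through a fixed loop of embedded arcs in the neighborhood which sweeps out $S$, passing exactly once over a disk about $S\cap S'$. Then retract the finger.

The based homotopy class of $\ell_S$ does not depend on $w$. Indeed $\pi_1(N-S)=\langle t\rangle$, because $S'$ kills the meridian of $S$. Any two choices of $w$ are therefore homotopic in $N-S$, if the foot of the arc is allowed to slide around $\gamma$. A generic homotopy is an isotopy whose arcs meet $\gamma$ only at the foot. The direction in which the finger is thickened is a normal vector field along $w$ with prescribed ends, and is unique up to homotopy since $S^2$ is simply-connected.

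Define $\ell_{S'}$ in the same way, using an arc $w'$ disjoint from $w$, and with both arcs otherwise disjoint from the two neighborhoods. Running the two loops independently gives a torus of immersions. Exactly one of these has a double point, at $S\cap S'$. So the commutator $[\ell_S,\ell_{S'}]$ is conjugate to $m_i^{\pm1}$, where $t^i$ is the class of the lobe formed from $w$, $w'$ and an arc of $\gamma$. By changing $w$ we can make $i$ any integer, without changing the commutator. Every $m_i$ is thus conjugate to $m_0^{\pm1}$, and is trivial.
\end{proof}

Let $\EE$ be the space of orientation-preserving embeddings $S^1\times D^3\to N$ whose cores represent $t$. Surgery defines a bundle over $\EE$. Write $N=M^\circ\cup([0,1]\times S^3)$, where $M^\circ$ is $M$ with two balls removed, and divide $S^1$ into two arcs $I_\pm$. Let $\EE_0\subset\EE$ consist of the embeddings that map $I_-\times D^3$ to $[0,1]\times S^3$ by a fixed product embedding, and map $I_+\times D^3$ into $M^\circ$.

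\begin{lemma}\label{trivial}
Over $\EE_0$, the surgery bundle is isomorphic to the product bundle with fiber $M$, compatibly with the markings.
\end{lemma}

\begin{proof}
For $e\in\EE_0$, the two removed balls and the $1$-handle $e(I_+\times D^3)$ form a ball $D_e\subset M$. The embedding $e$ identifies it with a fixed model $D$. The surgered manifold is obtained from $M$ by replacing $D_e$ with
$$D'=\bigl([0,1]\times(S^3-\operatorname{int}D^3)\bigr)\cup_{I_-\times S^2}(D^2\times S^2).$$
This is also a ball, since the second piece is a collar on $I_-\times S^2$. The identification of $\partial D'$ with $\partial D$ does not depend on $e$. Extend it once and for all to a diffeomorphism $D'\to D$. Together with the identity of $M-D_e$, this trivializes the bundle.
\end{proof}

\subsection{The $2$-parameter invariant}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{basic}, the $\SW_k$ define a homomorphism into the direct sum. We will find, for each $k\equiv3\pmod4$, a loop with $\SW_k\ne0$.

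Fix $e_0\in\EE_0$, and let $S$ be the factor of $S^2\times S^2$ with $\langle a,S\rangle=1$. Its class in $\pi_2(M^\circ)$ gives a loop of arcs with fixed endpoints, which by general position we take to be embedded. The square of this loop can be framed. So there is a loop $\ell$ in $\EE_0$, based at $e_0$, whose cores sweep out $p[S]$ for some $p\neq0$.

Let $f$ be the square of the diffeomorphism of Theorem~\ref{oneparam}, so that $\SW_k(f)\ne0$. The space $\EE$ has at most two components, so $f$ preserves each of them, and after an isotopy $f\circ e_0=e_0$. Since $f$ acts trivially on homology, Lemma~\ref{circles} shows that $f\circ\ell$ and $\ell$ have the same image in $\pi_1\emb(S^1,N)$. The kernel of $\pi_1(\EE)\to\pi_1\emb(S^1,N)$ is a quotient of $\pi_1\map(S^1,\SO(3))=\Z_2$, and hence is central. Replacing $\ell$ by its square, we get a homotopy $e_{u,s}\in\EE$, for $u\in[0,1]$ and $s\in S^1$, with
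$$e_{0,s}=\ell(s),\qquad e_{1,s}=f\circ\ell(s).$$

Form the marked family
$$\ZZ=N\times[0,1]\times S^1\big/(x,0,s)\sim(f(x),1,s)$$
over the torus. The embeddings $e_{u,s}$ give a trivialized $S^1\times D^3$ subbundle. Let $\ZZ'$ be the $M$-bundle obtained by surgery on it.

The moduli space $\M_k(\ZZ)$ is a closed oriented $1$-manifold, and the holonomy of $A$ around the core of $e_{u,s}$ maps it to $U(1)$. The holonomy is defined on all configurations, so its degree does not depend on the choice of admissible parameters. With the parameters of Lemma~\ref{surgery}, the degree is $\pm2\SW_k(\ZZ')$.

We may instead use parameters that depend only on $u$. Then $\M_k(\ZZ)$ is the product of the $s$-circle with a finite set of solutions, whose signed count is $\SW_k(f)$. Along each component the connection is fixed while the circle sweeps out $p[S]$. So the holonomy winds $\langle c_k,p[S]\rangle=2kp$ times, up to a universal sign. Comparing the two calculations gives
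$$\SW_k(\ZZ')=\pm\,kp\,\SW_k(f)\neq0 .$$

By Lemma~\ref{trivial}, $\ZZ'$ is trivial over the circle $u=0$. It therefore extends, as a marked family, over the cobordism obtained from $T^2\times[0,1]$ by attaching a $2$-handle along that circle. At the other end of the cobordism is an $M$-bundle over $S^2$ with the same invariant. Its clutching function is the required loop.

A subgroup of finite rank in $\bigoplus_k\Z$ involves only finitely many coordinates, so the image has infinite rank. The image is free abelian and $\pi_1\diff(M)$ is abelian, so the surjection onto the image splits.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{geom}]
Here $j=0$. Let $g$ be a metric of positive scalar curvature, and let $\lambda$ be a loop of diffeomorphisms. If the loop $\lambda^*g$ contracts through metrics of positive scalar curvature, then the bundle with clutching function $\lambda$ has such metrics on its fibers. The zero perturbation is admissible for every metric, so all the $\SW_k(\lambda)$ vanish by Lemma~\ref{basic}; compare~\cite{rub2}. Hence the invariants factor through the image of $\pi_1\diff(M)$ in the fundamental group of the space of metrics, and this image is an abelian group of infinite rank.

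Next let $\omega$ be a product form, and let $\mathcal S$ be the space of forms isotopic to it. Moser's theorem gives an exact sequence
$$\pi_1\symp(M,\omega)\longrightarrow\pi_1\diff(M)\longrightarrow\pi_1(\mathcal S).$$
The first group has rank at most one~\cite{gromov,am}, so the image of the second has infinite rank.
\end{proof}

\subsection{Discussion}

The space of self-homotopy equivalences of a simply-connected finite complex has finitely generated fundamental group. Theorem~\ref{main} therefore gives a group of infinite rank consisting of loops of diffeomorphisms that contract through homotopy equivalences. We have not determined whether these loops contract through homeomorphisms. To decide this by following the construction, one would need to understand the topological isotopy class of the diffeomorphism in Theorem~\ref{oneparam}, which may act non-trivially on $\pi_2(N)$.

The surgery bundle $\ZZ'$ has a second monodromy, namely the diffeomorphism of $S^2\times S^2$ induced by $f$. It acts trivially on homology, and the argument does not require us to know whether it is smoothly isotopic to the identity. All the Seiberg--Witten moduli spaces on $S^2\times S^2$ have even formal dimension, so the counts used here cannot address that point. The question of whether $S^2\times S^2$ has an exotic diffeomorphism, asked in~\cite{kpt}, remains open.

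\begin{thebibliography}{99}

\bibitem{am} M. Abreu and D. McDuff, \emph{Topology of symplectomorphism groups of rational ruled surfaces}, J. Amer. Math. Soc. \textbf{13} (2000).

\bibitem{akbulut} S. Akbulut, \emph{Scharlemann's manifold is standard}, Ann. of Math. \textbf{149} (1999).

\bibitem{ar} D. Auckly and D. Ruberman, \emph{Families of diffeomorphisms, embeddings, and positive scalar curvature metrics via Seiberg--Witten theory}, preprint, 2025.

\bibitem{baraglia} D. Baraglia, \emph{Non-trivial smooth families of K3 surfaces}, Math. Ann. \textbf{387} (2023).

\bibitem{bg} R. Budney and D. Gabai, \emph{Knotted $3$-balls in $S^4$}, arXiv:1912.09029.

\bibitem{bkk} M. Bustamante, M. Krannich and A. Kupers, \emph{Finiteness properties of automorphism spaces of manifolds with finite fundamental group}, Math. Ann. \textbf{388} (2024).

\bibitem{fs} R. Fintushel and R. Stern, \emph{Immersed spheres in $4$-manifolds and the immersed Thom conjecture}, Turkish J. Math. \textbf{19} (1995).

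\bibitem{gompf} R. Gompf, \emph{More Cappell--Shaneson spheres are standard}, Algebr. Geom. Topol. \textbf{10} (2010).

\bibitem{gromov} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985).

\bibitem{gl} M. Gromov and H. B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. \textbf{111} (1980).

\bibitem{iwase} Z. Iwase, \emph{Dehn-surgery along a torus $T^2$-knot}, Pacific J. Math. \textbf{133} (1988).

\bibitem{kpt} S. Kang, J. Park and M. Taniguchi, \emph{Exotic diffeomorphisms and psc metrics on the $4$-sphere}, arXiv:2611.37808.

\bibitem{konno} H. Konno, \emph{Diffeomorphism groups and gauge theory for families}, arXiv:2604.15087.

\bibitem{kosanovic} D. Kosanovi\'c, \emph{On homotopy groups of spaces of embeddings of an arc or a circle: the Dax invariant}, Trans. Amer. Math. Soc. \textbf{377} (2024).

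\bibitem{liliu} T.-J. Li and A.-K. Liu, \emph{Family Seiberg--Witten invariants and wall crossing formulas}, Comm. Anal. Geom. \textbf{9} (2001).

\bibitem{lin} J. Lin, \emph{The family Seiberg--Witten invariant and nonsymplectic loops of diffeomorphisms}, preprint, 2022.

\bibitem{mt} G. Meng and C. H. Taubes, \emph{$\underline{SW}=$ Milnor torsion}, Math. Res. Lett. \textbf{3} (1996).

\bibitem{nicolaescu} L. Nicolaescu, \emph{Notes on Seiberg--Witten theory}, Grad. Stud. Math. 28, Amer. Math. Soc., 2000.

\bibitem{os} P. Ozsv\'ath and Z. Szab\'o, \emph{Higher type adjunction inequalities in Seiberg--Witten theory}, J. Differential Geom. \textbf{55} (2000).

\bibitem{qiu} H. Qiu, \emph{Surgery formulas for Seiberg--Witten invariants and family Seiberg--Witten invariants}, preprint, 2024.

\bibitem{rub1} D. Ruberman, \emph{An obstruction to smooth isotopy in dimension $4$}, Math. Res. Lett. \textbf{5} (1998).

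\bibitem{rub2} D. Ruberman, \emph{Positive scalar curvature, diffeomorphisms and the Seiberg--Witten invariants}, Geom. Topol. \textbf{5} (2001).

\bibitem{smirnov} G. Smirnov, \emph{From flops to diffeomorphism groups}, Geom. Topol. \textbf{26} (2022).

\bibitem{tange} M. Tange, \emph{The link surgery of $S^2\times S^2$ and Scharlemann's manifolds}, Hiroshima Math. J. \textbf{44} (2014).

\bibitem{watanabe} T. Watanabe, \emph{Some exotic nontrivial elements of the rational homotopy groups of $\diff(S^4)$}, arXiv:1812.02448.

\end{thebibliography}

\end{document}
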